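\documentclass{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amsfonts,amssymb,amsthm,esint}
\providecommand{\R}{\mathbb{R}}
\newcommand{\e}{\varepsilon}
\newcommand{\D}{\mathcal D}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\step}[1]{\medskip\noindent\textbf{Step #1. }}
\newtheorem{definition}{Definition}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{assumption}{Assumption}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\title[The optimal gap for higher differentiability]{The optimal gap for higher differentiability under $(p,q)$-growth in all dimensions $n\geq3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study local minimizers of autonomous convex functionals with controlled $(p,q)$-growth. For every $n\geq3$ and every $p\geq2$ we find an explicit number $q_*(n,p)$ such that $|Du|^{\frac{p-2}2}Du\in W^{1,2}_{\rm loc}$ holds for all vector-valued minimizers if $q<q_*$, and fails for some smooth integrand if $q>q_*$. This property was previously known for $\frac qp<1+\frac2{n-1}$. For scalar minimizers it holds exactly when $\frac1p-\frac1q\leq\frac1{n-1}$, and if $p<\frac n2$ this is also the exact range of $W^{1,q}_{\rm loc}$-regularity.
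\end{abstract}
\maketitle

\section{Introduction}
This paper is about the interior regularity of minimizers of
\begin{equation}\label{eq:int}
\mathcal F[u]:=\int_\Omega f(Du)\,dx,\qquad u:\Omega\subset\R^n\to\R^N,\quad n\geq3,
\end{equation}
under the following growth and ellipticity conditions.
\begin{assumption}\label{ass}
The integrand $f$ belongs to $C^2(\R^{N\times n})$, and for some $0<\nu\leq L<\infty$ and all $z,\xi\in\R^{N\times n}$,
\[
\nu|z|^p\leq f(z)\leq L(1+|z|^q),\qquad \nu|z|^{p-2}|\xi|^2\leq\partial^2f(z)\xi\cdot\xi\leq L(1+|z|^2)^{\frac{q-2}2}|\xi|^2.
\]
\end{assumption}
\begin{definition}
A map $u\in W^{1,1}_{\rm loc}(\Omega,\R^N)$ with $f(Du)\in L^1_{\rm loc}(\Omega)$ is a local minimizer of $\mathcal F$ if $\int_\Omega(f(Du+D\phi)-f(Du))\,dx\geq0$ for all compactly supported $\phi\in W^{1,1}(\Omega,\R^N)$.
\end{definition}
Let $2\leq p<q$ and $V(z):=|z|^{\frac{p-2}2}z$. The basic regularity property of minimizers is
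\begin{equation}\label{HD}
V(Du)\in W^{1,2}_{\rm loc}(\Omega).
\end{equation}
It implies $Du\in L^{np/(n-2)}_{\rm loc}$, and it holds whenever $u\in W^{1,q}_{\rm loc}$, see \cite[Lemma 1]{S21}. The following results are known.
\begin{itemize}
\item[(A)] Esposito, Leonetti and Mingione \cite{ELM99} obtained $u\in W^{1,q}_{\rm loc}$ for $\frac qp<1+\frac2n$.
\item[(B)] Sch\"affner \cite{S21} proved $u\in W^{1,q}_{\rm loc}$ and \eqref{HD} for $\frac qp<1+\frac2{n-1}$, following the scalar result of Bella and Sch\"affner \cite{BS20}. To our knowledge this is the best published range under Assumption~\ref{ass}.
\item[(C)] De Filippis, Koch and Kristensen \cite{DKK} proved \eqref{HD} for $(n-3)q<(n-1)p$ under stronger hypotheses, which include $|\partial^2f|\lesssim1+|\partial f|^{\frac{q-2}{q-1}}$.
\end{itemize}
The counterexamples of Giaquinta and Marcellini \cite{G87,Mar91} require $\frac1p-\frac1q>\frac1{n-1}$, so they give no restriction when $p\geq n-1$.

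We determine the threshold for \eqref{HD}. With $p'=\frac p{p-1}$, consider the conditions
\begin{gather}
\frac{q-1}{p-1}<\Big(\frac n{n-2}\Big)^2,\label{C1}\\
\frac{q-p}{p+q-2}\,(n-1-t)\Big(q-1-\frac{q-2}t\Big)<p\qquad\text{for all }t\in[p',2].\label{C2}
\end{gather}
Both are monotone in $q$. Hence the exponents $q>p$ satisfying them form an interval $(p,q_*)$, with $q_*=q_*(n,p)$. Our main result consists of the next two theorems.

\begin{theorem}\label{T:1}
Let $n\geq3$, $N\geq1$, and let Assumption~\ref{ass} hold with $2\leq p<q<q_*(n,p)$. Then every local minimizer $u$ of $\mathcal F$ satisfies \eqref{HD}. There are $\kappa=\kappa(n,p,q)$ and $c=c(\nu,L,n,N,p,q)$ such that for all balls $B_R\Subset\Omega$
\begin{equation}\label{est:main}
\Big(\fint_{B_{R/2}}|Du|^{\frac{np}{n-2}}\Big)^{\frac{n-2}n}+R^2\fint_{B_{R/2}}|D(V(Du))|^2\leq c\Big(\fint_{B_R}1+f(Du)\Big)^\kappa.
\end{equation}
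\end{theorem}

\begin{theorem}\label{T:2}
Let $n\geq3$, $p\geq2$ and $q>q_*(n,p)$. There exist $N$, an integrand $f\in C^\infty(\R^{N\times n})$ satisfying Assumption~\ref{ass}, and a local minimizer $u$ of $\mathcal F$ in a ball for which \eqref{HD} fails. If $p\geq n-2$, then $u$ is H\"older continuous.
\end{theorem}

The left side of \eqref{C2} is concave in $t$, with critical point $t^2=(n-1)\frac{q-2}{q-1}$. This leads to three regimes.
\begin{itemize}
\item[(i)] Condition \eqref{C1} is decisive for $p=2$, where $q_*=1+(\frac n{n-2})^2$. It is also decisive for $n=3$ and $p\leq3$, where $q_*=9p-8$.
\item[(ii)] The endpoint $t=2$ is decisive for $n\geq7$ and $p\geq3$. The condition then reads $(n-3)q(q-p)<2p(p+q-2)$.
\item[(iii)] An interior value of $t$ is decisive in dimensions $3,4,5$ when $p$ is large. As $p\to\infty$, the ratio $q_*/p$ tends to approximately $7.60$, $3.41$ and $2.41$. The corresponding bounds in (B) are $2$, $\frac53$ and $\frac32$.
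\end{itemize}
In all cases $q_*>\frac{np}{n-2}$. Thus $u\in W^{1,q}_{\rm loc}$ for $q\leq\frac{np}{n-2}$, and this cannot be improved for general $N$, see Remark~\ref{R:1}. Theorem~\ref{T:2} also shows that (C) fails under Assumption~\ref{ass} alone.

For scalar minimizers the threshold is different.

\begin{theorem}\label{T:3}
Let $n\geq3$, $N=1$ and $2\leq p<q$. If Assumption~\ref{ass} holds and
\begin{equation}\label{M}
\frac1p-\frac1q\leq\frac1{n-1},
\end{equation}
then every local minimizer satisfies \eqref{HD}. It belongs to $W^{1,q}_{\rm loc}$ if moreover $q<\frac n{n-2}(2p-1)$, which follows from \eqref{M} when $p<\frac n2$. If \eqref{M} is violated, both conclusions fail for some $f$ satisfying Assumption~\ref{ass}.
\end{theorem}

We do not decide the endpoint $q=q_*$, nor the exact range of scalar $W^{1,q}$-regularity for $p\geq\frac n2$. The target dimension in Theorem~\ref{T:2} is large and depends on $n,p,q$.

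The proof of Theorem~\ref{T:1} is a bootstrap in fractional differentiability, as in \cite{ELM04,CKP14}. It uses the stress $\sigma=\partial f(Du)$, as in \cite{CKP14,DKK}, and the reduction to $(n-1)$-dimensional slices from \cite{BS21,BS20,S21}. The gain comes from the observation that fractional estimates improve the integrability of $\sigma$ on slices.

For Theorem~\ref{T:2} we prescribe $u$ and $\sigma$ and recover $f$ by convex extension, a strategy familiar from \cite{SY02,MS16}. The minimizer is singular along a line. At a sequence of scales we concentrate the stress on thin sets near this line, and there the stress sustains fast oscillations of $Du$. In regime (ii) these oscillations already violate \eqref{HD}. In the other regimes we transport the convexity which they create to the line, where it supports the next scales.

\section{Preliminary results}

Throughout, $d:=n-1$ and $T:=\frac{q-1}{p-1}$. We write $\lesssim$ and $\approx$ for inequalities up to constants. For $0\leq t<d$ we set
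\[
\overline r(t):=\frac1{q-1}\Big(q+\frac{pt}{d-t}\Big),
\]
and $\overline r(d):=\infty$. For $0\leq t\leq2$ we set
\[
\underline r(t):=\frac{dp'}{d+p'-t}\quad\text{if }t\leq p',\qquad \underline r(t):=\frac{2p+t(q-p)}{p+q-2}\quad\text{if }t\geq p'.
\]
Note that $\underline r(p')=p'$ and $\underline r\leq2$. At stage $t$ of the bootstrap, $\overline r(t)$ is the available integrability of the stress and $\underline r(t)$ is the required one.

\begin{lemma}\label{L:exp}
{\rm(a)} We have $q_*>\frac{np}{n-2}$ and $\frac1p-\frac1{q_*}<\frac1d$. If $q<q_*$, then $\overline r>\underline r$ on $[0,2]$.

{\rm(b)} If $q>q_*$, there are $t\in(1,d)$ and $\vartheta$ such that, with $m:=d-t$,
\begin{equation}\label{Q}
1<\vartheta<\frac{m(q-p)}{2p},\qquad \overline r(t)\Big(\frac m{p'}+\vartheta\Big)<m+\min\{t,2\}\vartheta,
\end{equation}
and one of the following holds:
\[
\text{\rm(I)}\quad 2<t<\vartheta+1,\qquad\qquad\text{\rm(II)}\quad t<2\ \text{ and }\ (\vartheta-1)\max\{1,m\}<1.
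\]
\end{lemma}
\begin{proof}
(a) Condition \eqref{C1} reads $T-1<\frac{4d}{(d-1)^2}$. For $q=\frac{np}{n-2}$ we have $T-1\leq\frac4{d-1}$, $(q-p)(d-t)<2p$ and $q-1-\frac{q-2}t\leq\frac q2$ on $[p',2]$, so \eqref{C1} and \eqref{C2} hold. If $\frac1p-\frac1q\geq\frac1d$, then $T-1\geq\frac{p^2}{(p-1)(d-p)}\geq\frac4{d-2}>\frac{4d}{(d-1)^2}$, so $q>q_*$.

For $t\geq p'$, the inequality $\overline r(t)>\underline r(t)$ is a rearrangement of \eqref{C2}. For $t\leq p'$ and $y=\frac{d-t}{p'}$ it reads
\begin{equation}\label{single}
T<(1+y)\Big(\frac{T-1}d+\frac1y\Big).
\end{equation}
The right side is at least $(1+\sqrt{(T-1)/d})^2$, which exceeds $T$ exactly when \eqref{C1} holds.

(b) We find, for $q=q_*$, a pair $(t,\vartheta)$ that satisfies \eqref{Q} with non-strict inequalities, and either $t=2<d$, or $1\leq t<2$ and $(\vartheta-1)\max\{1,m\}<1$. This suffices. Indeed, for $q>q_*$ the two inequalities involving $q$ become strict, and we may then increase slightly first $\vartheta$ and then $t$.

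Let $q=q_*$. If equality holds in \eqref{C2} at some $t$, we take $\vartheta=\frac{m(q-p)}{2p}$. Then $\vartheta\geq\frac{p+q-2}q\geq1$, and the second relation in \eqref{Q} is an equality. This settles the case of equality at $t=2$. From now on \eqref{C2} is strict at $t=2$.

Suppose that equality holds in \eqref{C1}. Take $m=\frac{p'(d-1)}2$ and $\vartheta=1$. Then $t\geq1$ and $\frac{m(q-p)}{2p}=\frac d{d-1}$. Equality holds in \eqref{single} with $y=m/p'$, and hence in the second relation of \eqref{Q}. If $t\geq2$, then $d\geq3$ and
\[
\frac qp=1+\frac{T-1}{p'}\geq1+\frac{2d}{(d-1)(d-2)}>\frac{d^2+1}{d(d-2)},
\]
which contradicts \eqref{C2} at $2$. So $t<2$.

In the remaining case \eqref{C1} is strict, and by \eqref{single} so is \eqref{C2} at $p'$. Equality in \eqref{C2} is therefore attained at the critical point $t\in(p',2)$, where $t^2(q-1)=d(q-2)$. With $y=1/T$ this gives
\[
1-y=\frac{dp'}{m^2}\,y(1+y),\qquad\vartheta=\frac{d(1+y)}{2m}.
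\]
If $y\geq\frac md$, then $1-y>\frac1m+\frac1d>\frac td=1-\frac md$, which is absurd. Hence $y<\frac md$ and $m(\vartheta-1)<\frac t2<1$. If $m<1$, then $d=2$, $m>2-\sqrt2$ and $y<\frac{m^2}2$, so that $\vartheta<\frac1m+\frac m2<2$.
\end{proof}

Subtracting an affine function from $f$ does not change the local minimizers. We call $f$ normalized if $f(0)=0$ and $\partial f(0)=0$. Normalization preserves Assumption~\ref{ass} up to the values of the constants.

\begin{lemma}\label{L:point}
Let $f$ be normalized and satisfy Assumption~\ref{ass}. For $z_1,\dots,z_4\in\R^{N\times n}$ put $\sigma_i=\partial f(z_i)$ and $\D_{ij}=(\sigma_i-\sigma_j)\cdot(z_i-z_j)$. Then
\begin{gather}
|z_1-z_2|^p+|V(z_1)-V(z_2)|^2\lesssim(|z_1|+|z_2|)^{p-2}|z_1-z_2|^2\lesssim\D_{12},\label{P1}\\
\D_{12}\geq\lambda|\sigma_1|-C\lambda^q\qquad\text{for }\lambda\geq\max\{1,|z_2|\}.\label{P2}
\end{gather}
In particular $|z_1|^{p-1}\lesssim|\sigma_1|$ and $|z_1|^p+|\sigma_1|^{q'}\lesssim1+\sigma_1\cdot z_1$. For $t\in[p',2]$ and $r>\underline r(t)$ there is $\tau>t$ such that
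\begin{equation}\label{P3}
|\sigma_1-\sigma_2||z_3-z_4|\lesssim S^{\frac r\tau}\D^{1-\frac1\tau},\qquad S:=1+|\sigma_1|+|\sigma_2|,\quad\D:=\sum_{i,j}\D_{ij}.
\end{equation}
\end{lemma}
\begin{proof}
Estimate \eqref{P1} is standard. By convexity, $\D_{12}\geq\sigma_1\cdot v-f(z_2+v)+f(z_2)$ for every $v$, and this gives \eqref{P2}. Since $\partial^2f$ is symmetric and nonnegative,
\begin{equation}\label{P4}
|\sigma_1-\sigma_2|^2\lesssim(1+|z_1|+|z_2|)^{q-2}\D_{12}.
\end{equation}
We claim that the left side of \eqref{P3} is bounded, up to a constant, by each of
\[
S\D^{\frac1p},\qquad S^{\frac q{p+q-2}}\D^{\frac12},\qquad S^{\frac q2}\D^{\frac12+\frac1p}.
\]
The first and third bounds follow from \eqref{P1} and \eqref{P4}. For the second, let $\Lambda=S^{2/(p+q-2)}$. If $|z_3|+|z_4|\geq\Lambda$, we use $|z_3-z_4|\lesssim\Lambda^{1-p/2}\D^{1/2}$ and $|\sigma_1-\sigma_2|\leq S$. Otherwise it suffices to show $|\sigma_1-\sigma_2|\lesssim\Lambda^{(q-2)/2}\D^{1/2}$. This is \eqref{P4} if $|z_1|,|z_2|\leq2\Lambda$. If not, then $\D\gtrsim\Lambda^p$, and we use $S=\Lambda^{(q-2)/2}\Lambda^{p/2}$.

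Geometric means of the first two bounds give $S^{\underline r(\tau)/\tau}\D^{1-1/\tau}$ for all $\tau\in[p',2]$. This proves \eqref{P3} for $t<2$. For $t=2$ we take a geometric mean of the last two bounds, with a small weight on the third.
\end{proof}

The next two lemmas are used for the counterexamples. We write $\langle z\rangle=(1+|z|^2)^{1/2}$ and
\[
\Psi(s,\mu):=\min\{s^2\mu^{2-q},s^{q'}\}.
\]
The extension by a convex envelope follows ideas of \cite{ALM,KK}.

\begin{lemma}\label{L:ext}
Let $2\leq p\leq q$ and $X\subset\R^n$. Let $z,\sigma:X\to\R^{N\times n}$ and $\varphi:X\to\R$ be smooth. Suppose that $z$ is a proper embedding and that $\mathsf l(z)\geq\langle z\rangle$ on $X$ for some linear functional $\mathsf l$. Suppose also that
\begin{equation}\label{def:B}
B(x,y):=\varphi(y)-\varphi(x)-\sigma(x)\cdot(z(y)-z(x))
\end{equation}
satisfies, for all $x,y\in X$,
\begin{equation}\label{E}
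B(x,y)\gtrsim(\langle z(x)\rangle+\langle z(y)\rangle)^{p-2}|z(x)-z(y)|^2+\Psi(|\sigma(x)-\sigma(y)|,\langle z(y)\rangle).
\end{equation}
Let $X'$ be closed in $X$ and contained in its interior. Then there is $f\in C^\infty$ satisfying Assumption~\ref{ass} with $\partial f(z)=\sigma$ on $X'$.
\end{lemma}
\begin{proof}
\step1 A $C^{1,1}_{\rm loc}$ extension.

We subtract from $(\varphi,\sigma)$ the value and gradient of $\delta\langle\cdot\rangle^p$ at $z$. The contribution of this function to $B$ and to the $\Psi$-term is bounded by $C\delta$ times the first term on the right of \eqref{E}. (For $\Psi$, use the first entry of the minimum if $\langle z(x)\rangle\leq2\langle z(y)\rangle$, and the second otherwise.) So \eqref{E} persists for small $\delta$. For the new data define
\[
a_y(\xi)=\varphi(y)+\sigma(y)\cdot v,\qquad P_y(\xi)=a_y(\xi)+K(\langle z(y)\rangle^{q-2}|v|^2+|v|^q),\qquad v=\xi-z(y).
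\]
For large $K$, Young's inequality and \eqref{E} give $P_y(\xi)-a_x(\xi)\geq\frac12B(x,y)+|v|^2$. Hence $P=\inf_yP_y$ is attained, continuous and superlinear. Its convex envelope $F$ satisfies $a_y\leq F\leq P_y$, so $F$ has value $\varphi(y)$ and gradient $\sigma(y)$ at $z(y)$. Also $|F|\leq C_K\langle\cdot\rangle^q$. Using this for one admissible $K$, we find $|\sigma|\leq C\langle z\rangle^{q-1}$ with $C$ independent of $K$.

Fix $\xi$ and a subgradient $\tau$ of $F$ at $\xi$, so that $|\tau|\leq C_K\langle\xi\rangle^{q-1}$. By Carath\'eodory's theorem, $\xi=\sum\theta_i\xi_i$ and $F(\xi)=\sum\theta_iP_{y_i}(\xi_i)$ for a convex combination with at most $Nn+1$ positive weights. Then $\tau=\partial P_{y_i}(\xi_i)$, and therefore $v_i=\xi_i-z(y_i)$ satisfies
\[
|v_i|\leq CK^{-\frac1{q-1}}\langle z(y_i)\rangle+C_K\langle\xi\rangle.
\]
Since $\sum\theta_i\langle z(y_i)\rangle\leq\mathsf l(\xi)+C\sum\theta_i|v_i|$, for large $K$ we get $\sum\theta_i(\langle z(y_i)\rangle+|v_i|)\lesssim\langle\xi\rangle$. We now move the point $\xi_i$ of largest weight by $h/\theta_i$. This gives
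\[
F(\xi+h)\leq F(\xi)+\tau\cdot h+C\langle\xi\rangle^{q-2}|h|^2\qquad\text{for }|h|\leq1.
\]
Thus $F_1=F+\delta\langle\cdot\rangle^p$ is in $C^{1,1}_{\rm loc}$ and extends the original data. Its Hessian lies between $c\langle\xi\rangle^{p-2}$ and $C\langle\xi\rangle^{q-2}$.

\step2 Smoothing.

It suffices to approximate $F_1$ locally in $C^1$ by smooth functions that have the same value and gradient on the closed set $z(X')$ and satisfy the Hessian bounds up to a factor $2$. A partition of unity and the addition of a constant then give $f$.

Away from $z(X')$ we mollify. Near a point of $z(X')$ we choose coordinates $(s,s')$ in which $z(X)=\{s'=0\}$. Write $F_1=J+H$, where $J$ is the first-order Taylor polynomial in $s'$. Then $J$ is smooth, and $H$ and $\nabla H$ vanish for $s'=0$. Mollify $H$ in $s$ at scale $\e$ and in $s'$ at scale $\e'$. As $\e,\e'\to0$, this preserves the Hessian bounds up to a uniformly small error. For fixed $\e$, the first-order Taylor polynomial in $s'$ of the mollified $H$ tends to zero in $C^2$ as $\e'\to0$. Subtracting it gives the required approximation.
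\end{proof}

\begin{lemma}\label{L:min}
Let Assumption~\ref{ass} hold, $u\in W^{1,1}\cap L^q$ and $\sigma=\partial f(Du)\in L^{q'}$. If $\dv\sigma=0$ and $\dv(\sigma^Tu)=\sigma\cdot Du\in L^1$ in the sense of distributions, then $u$ is a local minimizer.
\end{lemma}
\begin{proof}
Let $f^*$ be the convex conjugate of $f$. The functions $f(Du)$ and $f^*(\sigma)$ are bounded below and sum to $\sigma\cdot Du$, so both are locally integrable. Let $w=u+\phi$ be a competitor, let $\zeta\geq0$ be a cut-off function equal to $1$ near $\operatorname{supp}\phi$, and let $w_\e,u_\e$ denote mollifications. For small $\e$,
\[
\int\zeta f(Dw_\e)\geq\int\zeta(\sigma\cdot Dw_\e-f^*(\sigma))=-\int\big(\sigma^Tu_\e\cdot\nabla\zeta+\zeta f^*(\sigma)\big)\longrightarrow\int\zeta f(Du).
\]
Jensen's inequality yields $\int\zeta f(Dw)\geq\int\zeta f(Du)$.
\end{proof}

\section{Higher differentiability - Proof of Theorem~\ref{T:1}}

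\begin{proof}[Proof of Theorem~\ref{T:1}]
Let $f$ be normalized and $Q_\rho=(-\rho,\rho)^n$. In Steps 1--3 we consider a minimizer $v\in W^{1,q}(Q_1,\R^N)$ with mean zero. We set $\sigma=\partial f(Dv)$, $e=\sigma\cdot Dv$ and
\[
E=\int_{Q_1}1+f(Dv),\qquad\D(x,y)=(\sigma(x)-\sigma(y))\cdot(Dv(x)-Dv(y)),\qquad\D_h(x)=\D(x,x+h).
\]
We also write $\Delta_hw=w(\cdot+h)-w$. The field $\sigma\in L^{q'}$ is divergence free.

We call a function $M\geq0$ on an interval \emph{controlled} if $\int M^\delta\leq CE^\kappa$ for some $\delta>0$. Here $\delta,C,\kappa$ must be independent of $v$ and of the increment $h$. Sums, products and positive powers of controlled functions are controlled. We consider two properties, each required for all $\rho<1$:
\begin{itemize}
\item[$H(t)$:] $\Phi(h,\rho):=\int_{Q_\rho}\D_h\leq CE^\kappa|h|^t$ for $|h|\leq\frac{1-\rho}2$.
\item[$S(r)$:] the functions $a\mapsto\|\sigma\|_{L^r(Q_\rho\cap\{x_i=a\})}$, $1\leq i\leq n$, are controlled.
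\end{itemize}

\step1 If \eqref{M} holds, then $S(q')$ and $H(0)$ hold.

By \eqref{M}, $W^{1,p}$ embeds into $L^q$ on $d$-dimensional cubes. For almost every $a\in(\frac12,1)$, the divergence theorem gives
\[
\int_{Q_a}e\leq\int_{\partial Q_a}|\sigma||v|\lesssim\Big(\int_{\partial Q_a}1+e\Big)^{\frac1{q'}}\Big(\int_{\partial Q_a}|v|^p+|Dv|^p\Big)^{\frac1p}.
\]
Choosing a suitable $a\in(\rho,\rho')$ and using Young's inequality, we get
\[
\int_{Q_\rho}e\leq\frac12\int_{Q_{\rho'}}e+C(\rho'-\rho)^{-2q}E^{q/p}.
\]
By the standard iteration lemma \cite[Lemma 6.1]{Giu},
\begin{equation}\label{est:e}
\int_{Q_\rho}e\leq C(\rho)E^{q/p}.
\end{equation}
This gives $S(q')$. Then $\Phi(h,a)\leq\int_{\partial Q_a}|\Delta_h\sigma||\Delta_hv|$ is controlled, which gives $H(0)$.

\step2 For $0<t<2$, $H(t)$ implies $S(r)$ for all $r<\overline r(t)$.

Fix $s\in(0,t)$ with $r<\overline r(s)$, and let $\Gamma=Q_\rho\cap\{x_i=a\}$. By $H(t)$ and Fubini's theorem,
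\[
M(a):=1+\int_\Gamma e+\iint_{x,y\in\Gamma,\ |x-y|\leq\frac{1-\rho}2}\frac{\D(x,y)}{|x-y|^{d+s}}
\]
is controlled. The fractional Sobolev inequality for $V(Dv)$ on $\Gamma$ shows that
\[
|\Gamma\cap\{|Dv|>\lambda\}|\lesssim(M\lambda^{-p})^{\frac d{d-s}}.
\]
Let $R=C_1(M\lambda^{-p})^{1/(d-s)}$ with $C_1$ large, and let $\lambda\geq C_2M^{1/p}$, so that $R\leq\frac{1-\rho}2$. For every $x\in\Gamma$, at least half of the points $y\in\Gamma\cap B_R(x)$ satisfy $|Dv(y)|\leq\lambda$. If $|\sigma(x)|\geq C_3\lambda^{q-1}$, then $\D(x,y)\geq\lambda^q$ for these $y$, by \eqref{P2}. Therefore
\[
|\Gamma\cap\{|\sigma|\geq C_3\lambda^{q-1}\}|\lesssim M\lambda^{-q}R^s\lesssim M^{\frac d{d-s}}\lambda^{-(q-1)\overline r(s)},
\]
and $S(r)$ follows.

\step3 Let $t\in[0,2]$. Assume $H(0)$, $H(s)$ for all $0<s<t$, and $S(r)$ for some $r>\max\{1,\underline r(t)\}$. Then $H(\min\{2,t_2\})$ holds for some $t_2>t$.

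The parallelogram identity gives
\[
2\D_h+2\D_h(\cdot+h)=\D_{2h}+\Delta_h^2\sigma\cdot D\Delta_h^2v.
\]
Hence, for almost every $a>\rho+|h|$,
\begin{equation}\label{est:par}
4\Phi(h,\rho)\leq\Phi(2h,a)+I(a),\qquad I(a):=\int_{\partial Q_a}|\Delta_h^2\sigma||\Delta_h^2v|.
\end{equation}
Put
\[
S_h=1+\sum_{k=0}^2|\sigma(\cdot+kh)|,\qquad\overline\D_h(x)=\int_0^1\sum_{k,l\in\{0,1,2,b,1+b\}}\D(x+kh,x+lh)\,db.
\]
Take $s<t$ close to $t$, or $s=0$ if $t=0$. Then $\|S_h\|_{L^r(\partial Q_a)}$ and $|h|^{-s}\|\overline\D_h\|_{L^1(\partial Q_a)}$ are controlled. Moreover $|\Delta_h^2v|\leq|h|\int_0^1|\Delta_hDv(\cdot+bh)|\,db$.

If $t\geq p'$, then \eqref{P3} and H\"older's inequality give
\[
I(a)\lesssim|h|\,\|S_h\|_{L^r(\partial Q_a)}^{r/\tau}\|\overline\D_h\|_{L^1(\partial Q_a)}^{1-1/\tau}\qquad\text{with }\tau>t.
\]
If $t<p'$, we may assume $r\leq p'$. Then $\theta=d(\frac1r-\frac1{p'})\in[0,1-\frac t{p'})$. The Gagliardo--Nirenberg inequality on the faces and \eqref{P1} give
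\[
I(a)\lesssim\|S_h\|_{L^r(\partial Q_a)}\|\Delta_h^2v\|_{L^{r'}(\partial Q_a)}\lesssim|h|^{1-\theta}\|S_h\|_{L^r(\partial Q_a)}\|\overline\D_h\|_{L^1(\partial Q_a)}^{1/p}.
\]
In both cases $|h|^{-t_1}I$ is controlled for some $t_1>t$. For small $\e>0$ we choose a suitable $a\in(\rho+|h|^\e,\rho+2|h|^\e)$ in \eqref{est:par}, and obtain
\[
\Phi(h,\rho)\leq\tfrac14\Phi(2h,\rho+2|h|^\e)+CE^\kappa|h|^{t_2},\qquad t<t_2\neq2,
\]
uniformly for $\rho$ in compact subsets of $(\frac12,1)$. We iterate along $h,2h,4h,\dots$ up to a fixed small scale and then use $H(0)$. The enlargements of the cube form a geometric series with small sum. The claim follows.

\step4 Conclusion.

Let $t$ be the supremum of all $s\leq2$ for which $H(s)$ holds. Steps 1 and 2 and Lemma~\ref{L:exp}(a) verify the hypotheses of Step 3. Hence $t=2$ and $H(2)$ holds.

Now let $u$ be a local minimizer and $Q_1\Subset\Omega$. We regularize as in \cite{ELM99}. Let $u_\e$ be mollifications of $u$, and choose $\delta_\e>0$ with $\delta_\e\int_{Q_1}\langle Du_\e\rangle^q\to0$. Let $v_\e$ minimize the functional with integrand $f_\e=f+\delta_\e(\langle\cdot\rangle^q-1)$ in $u_\e+W_0^{1,q}(Q_1)$. The $f_\e$ satisfy Assumption~\ref{ass} uniformly, and Jensen's inequality gives
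\[
\limsup_{\e\to0}\int_{Q_1}f_\e(Dv_\e)\leq\int_{Q_1}f(Du).
\]
By lower semicontinuity, minimality and strict convexity, $v_\e\rightharpoonup u$ in $W^{1,p}$. The convergence is strong, because $|z-z'|^p\lesssim f(z)+f(z')-2f(\frac{z+z'}2)$. Thus $H(2)$ and \eqref{P1} give
\[
\int_{Q_{1/2}}|\Delta_hV(Du)|^2\leq C|h|^2\Big(\int_{Q_1}1+f(Du)\Big)^\kappa.
\]
Sobolev's inequality, scaling and covering yield \eqref{est:main}.
\end{proof}

\section{Optimality - Proof of Theorem~\ref{T:2}}

We first construct some homogeneous fields on $\R^d$. For $0<b<d$, a \emph{pair of order $b$} consists of maps $w$ and $\Sigma$, smooth on $\R^d\setminus\{0\}$ and with values in some $\R^k$ and $\R^{k\times d}$, such that:
\begin{itemize}
\item each row of $\Sigma$ is the divergence of an antisymmetric matrix field (its \emph{potential}), homogeneous of degree $1-b$;
\item $W(x,y)=\Sigma(x)^Tw(y)$ satisfies $W(Ox,Oy)=OW(x,y)$ for all orthogonal $O$.
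\end{itemize}
In particular $\dv\Sigma=0$ in $\R^d$.

\begin{lemma}\label{L:pairs}
{\rm(a)} Let $a,b>0$ and $m=a+b<d$. There is a pair of order $b$, with $w$ homogeneous of degree $1-a$, such that
\[
\Sigma(x)\cdot Dw(y)=|x|^{-b}|y|^{-a}K(c),\qquad c:=\frac{x\cdot y}{|x||y|},
\]
for a polynomial $K$ with $K(1)>0$. If $m<d-2$, we can arrange $K(1)-K(c)\gtrsim1-c$ on $[-1,1]$.

{\rm(b)} Let $0<b<d$ and $\gamma>0$. There is a pair of order $b$ such that $w\in C_c^1(B_1)$, the map $w(y)-Dw(0)y$ is homogeneous of degree $1+\gamma$ near $0$, and
\begin{equation}\label{cone}
\Sigma(x)\cdot(Dw(0)-Dw(y))\geq|x|^{-b}\min\{1,|y|\}^\gamma.
\end{equation}
\end{lemma}
\begin{proof}
Write $\varrho=|y|$, $s=1-c^2$ and $\mathsf R=\varrho\partial_\varrho$. Let $\chi(\varrho,c)$ be a polynomial in $c$ with smooth coefficients, put $\psi=|x|^{-b}\chi$, and define
\[
W_i=\sum_j\partial_{x_j}\big(\psi\,(x_jy_i-x_iy_j)\big)=(d-1-b)\psi y_i-(y\cdot\nabla_x\psi)x_i.
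\]
Expanding in monomials of $y$, we obtain a pair with $W=\Sigma^Tw$. It satisfies $\Sigma(x)\cdot Dw(y)=\dv_yW=|x|^{-b}\mathcal L\chi$, where
\[
\mathcal L=(d-1-b)(d+\mathsf R)-\big(c(1+\mathsf R)+s\partial_c\big)(s\partial_c-bc).
\]

(a) The choice $\chi=\varrho^{-a}c^k$, with $k$ odd and large, gives
\[
K(c)=c^k(K_1+As)-k(k-1)s^2c^{k-2},\qquad K_1=(d-1)(d-m),\quad A=k(1+m)+ab.
\]
Let $m<d-2$. Then $K_1>2(d-1)>2(1+m)$, so $A<kK_1/2$. For $c\geq0$ we get
\[
K(c)\leq\frac{K_1+As}{1+ks/2}\leq K_1-\delta s
\]
with $\delta>0$. For $c<0$ we get $K(c)\leq k(k-1)s^2e^{-(k-2)s/2}<3<K_1$.

(b) Put $\kappa=d-b$ and $\mathsf S=2s\partial_s$. On functions of $(\varrho,s)$,
\[
\mathcal L=(d-1+\mathsf S)(\kappa+\mathsf R-\mathsf S)+s(\mathsf S-\mathsf R)(b+\mathsf S).
\]
Let $H$ be smooth and nondecreasing, equal to $\varrho^\gamma$ for $\varrho\leq1$ and constant for $\varrho\geq2$. Let $\chi_1=s^{\kappa/2}H(\varrho\sqrt s)$. Then
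\[
\mathcal LH=(d-1)\kappa H+(d-1-bs)\mathsf RH,\qquad\mathcal L\chi_1=\kappa s(d+\mathsf R)\chi_1\geq0.
\]
We have $d-1-bs\geq0$ for $s\leq\frac12$, and $\mathcal L\chi_1\gtrsim H$ for $s\geq\frac12$. Hence $\mathcal L(H+A\chi_1)\gtrsim H$ for large $A$.

Cutting off $\chi_1$ for $s\lesssim\delta$ causes an error $O(\delta^{\kappa/2}H)$. The resulting function, divided by $H$, is smooth on $(0,\infty)\times[0,1]$ and independent of $\varrho$ for small and for large $\varrho$. We may therefore replace it by a Bernstein polynomial in $s$ of high degree and keep the lower bound.

This gives a pair $(\Sigma_1,w_1)$ with $\Sigma_1(x)\cdot Dw_1(y)\gtrsim|x|^{-b}H(|y|)$. Here $w_1$ is homogeneous of degree $1+\gamma$ near $0$ and of degree $1$ near infinity. The choice $\chi=1$ gives a pair $(\Sigma_0,w_0)$ with $w_0=y$ and $\Sigma_0\cdot Dw_0=(d-1)\kappa|x|^{-b}$. We take $\Sigma=(\Sigma_0,\Sigma_1)$ and $w=\zeta\,(w_0,-w_1)$, where $\zeta$ is a radial cut-off function with $\zeta=1$ on $B_1$ and $\sup|y||\nabla\zeta|$ small. Then \eqref{cone} holds after rescaling.
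\end{proof}

Fix $q>q_*$. Assumption~\ref{ass} becomes weaker as $q$ grows, so by Lemma~\ref{L:exp}(a) we may assume \eqref{M}. Let $t,m,\vartheta$ be as in Lemma~\ref{L:exp}(b). Write $x=(x',x_n)$ and $r=r_x=|x'|$, and let
\[
X=\{0<r\leq1,\ |x_n|\leq\tfrac12\},\qquad\mu=r^{-m/p}.
\]
The gradient of our minimizer will have size $\mu$. We identify $\mathbb C$ with $\R^2$.

A \emph{block} is a smooth triple $(u,\sigma,\varphi)$ on $X$ with $\dv\sigma=0$ and $d\varphi=\sigma\cdot dz$, where $z=Du$. Its function $B$ from \eqref{def:B} satisfies
\begin{equation}\label{path}
B(x,y)=\int_x^y(\sigma-\sigma(x))\cdot dz.
\end{equation}
When blocks are placed in separate components of the target, their functions $B$ add. We abbreviate $[F]=|F(x)-F(y)|$ and $r_{\min}=\min\{r_x,r_y\}$, and set
\[
G=r_{\min}^{-m}\frac{|x'-y'|^2}{(r_x+r_y)^2},\qquad G^+=G+r_{\min}^{-m}|x_n-y_n|^2,\qquad\mathcal E=\mu(r_{\min})^{p-2}[z]^2+\Psi([\sigma],\mu(y)).
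\]
We call $(x,y)$ \emph{near} if $|x'-y'|\leq r_x/10$, and \emph{far} otherwise. For far pairs $G\approx G^+\approx r_{\min}^{-m}$. Our aim is $B\gtrsim\mathcal E$. Note that
\begin{equation}\label{slow}
|z|+r|\nabla'z|+|\partial_nz|\lesssim\mu\quad\Longrightarrow\quad\mu(r_{\min})^{p-2}[z]^2\lesssim G^+.
\end{equation}

For a small scale $\ell$ and a small fixed $\eta>0$ we define the following powers of $\ell$:
\begin{gather*}
\rho=\ell^\vartheta,\qquad\Lambda=\ell^{-m/p},\qquad S=\Lambda^{p-1}/\rho,\qquad\lambda=S^{\frac1{q-1}},\qquad R=\lambda^{-p/m},\\
A=\rho^{\min\{t,2\}-\eta}\Lambda^{-p},\qquad\varsigma=A\rho^{-1}\ell^{2-d}.
\end{gather*}
For small $\eta$, Lemma~\ref{L:exp}(b) gives
\begin{gather}
\Lambda^{p-q}\leq\rho^{2+\eta},\qquad SA\leq\lambda^{p-1}R^d,\qquad\rho\leq\varsigma\leq\ell,\label{par1}\\
\ell^2\leq\rho,\qquad A\ell\leq\rho^d\qquad\text{in case (II)}.\label{par2}
\end{gather}
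The first inequality implies $S^2\Lambda^{2-q}\leq\Lambda^p$, $\lambda\ll\Lambda$ and $\ell\ll R$. We fix an integer $J\geq2$ such that $\e:=1/J$ satisfies $(d+10)\e\leq\eta$. We also fix $k_0\geq3$ such that $\rho_0:=\rho^{k_0}$ satisfies $\rho_0^{-m}\geq S\Lambda$. Constants may depend on these choices, but not on $\ell$.

The next lemma is the core of the construction.

\begin{lemma}\label{L:scale}
For all small $\ell$ there are a block, with target dimension independent of $\ell$, and a function $P(x,y)\geq0$ with the following properties.
\begin{itemize}
\item[(a)] $z$ and $\sigma$ vanish outside $\mathcal A=\{\rho_0\leq r\leq5R\}$, and $u,\varphi$ vanish for $r\geq5R$. Moreover
\[
|z|\lesssim\min\{\mu,\Lambda\},\qquad|\sigma|\lesssim S,\qquad|\varphi|\lesssim\ell^{-m},\qquad\int_X|\sigma|^{q'}+|\sigma\cdot z|\lesssim R.
\]
\item[(b)] $B\geq P-CG$ and $\mathcal E\lesssim P+G^+$.
\item[(c)] $P(x,y)\gtrsim\lambda|\sigma(x)|$ if $r_y\geq10R$.
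\item[(d)] In case {\rm(I)}, $\int\mu^{p-2}|D^2u|^2\,dx'\gtrsim\rho^{-\e}x_n^2$. In case {\rm(II)},
\[
P(x,y)\gtrsim\rho^{-\e-(1+\e)(m+2)}|x'-y'|^2\qquad\text{if }r_x,r_y\in[\rho^2,\rho].
\]
\end{itemize}
\end{lemma}

\begin{proof}
For $1\leq i\leq d$ let $\hat x_i\in\R^{d-1}$ be $x'$ with its $i$-th coordinate removed. Consider the subsets of $\R^d$
\[
F_i=\{|x_i|\leq2\rho,\ |\hat x_i|\leq2\ell\},\qquad E_i=F_i\cap\{\ell\leq|\hat x_i|\leq\ell+\varsigma\},
\]
so that $|E_i|\approx A$. With $\beta=d-\e$ define
\[
\omega=\sum_i\Big(S\mathbf 1_{E_i}+SA\ell\rho^{-2}(\rho+|\hat x_i|)^{2-d}\mathbf 1_{F_i}\Big),\qquad g=(\rho^2+|\cdot|^2)^{-\beta/2}*\omega.
\]
In case (I) the terms with $\mathbf 1_{F_i}$ are omitted. By \eqref{par2}, $\omega\lesssim S$ and $\int\omega\approx SA$. Hence
\begin{equation}\label{g}
\rho^\e\omega\lesssim g\lesssim S,\qquad|\nabla^kg|\lesssim\rho^{-k}g,\qquad g\gtrsim SA(\ell+r)^{-\beta},
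\end{equation}
and $g\approx SAr^{-\beta}$ for $r\geq4\ell$. Put $\gamma=m(q-2)/p$ and
\[
H=\lambda\min\{1,r/R\}^\gamma=\min\{\lambda,S\mu^{2-q}\}.
\]
Then
\begin{equation}\label{gH}
\Psi(g(x),\mu(y))\lesssim g(x)H(y),\qquad g^2\mu^{2-q}\lesssim gH\lesssim(\ell+r)^{-m}\quad\text{for }r\leq10R.
\end{equation}
The first two estimates follow from $g\lesssim S=\lambda^{q-1}$. The last one follows from \eqref{par1} for $r\lesssim\ell$ and for $r\approx R$. In between, $gH$ is comparable to a multiple of a power of $r$.

We place the blocks of Steps 1--3 in separate components. All their stresses will be bounded by $Cg$. Let $\theta=\min\{1,|x'-y'|/\rho\}$.

\step1 Concentration of the stress.

Take $(\Sigma,w)$ from Lemma~\ref{L:pairs}(b) with $b=\beta$. Cutting off the potential gives a divergence-free field $\Sigma_s$ that equals $\Sigma$ on $B_s$ and vanishes outside $B_{2s}$. With radial mollifiers $\phi_s$ supported in $B_s$, and a large constant $C_0$, let
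\[
\sigma=(\sigma',0),\qquad\sigma'=\Sigma_\ell*\phi_\rho*\omega+C_0SA\,\Sigma_{2R}*\phi_\ell.
\]
The first term vanishes for $r\geq6\ell$. Thus $|\sigma|+\rho|\nabla\sigma|\lesssim g$, and $r|\nabla\sigma|\lesssim g$ for $r\geq6\ell$. Let $\bar z=\lambda Dw(0)$ and
\[
u=\bar zx'+\zeta(r/\ell)\big(\lambda Rw(x'/R)-\bar zx'\big),
\]
where $\zeta=0$ on $[0,8]$ and $\zeta=1$ on $[9,\infty)$. Then $|z-\bar z|+r|\nabla z|\lesssim H$ and $z=0$ for $r\geq R$, so \eqref{slow} applies.

The form $\sigma\cdot dz$ is supported in $\{8\ell\leq r\leq R\}$ and is invariant under $O(d)$. It is therefore exact, with a radial primitive $\varphi$ that vanishes for $r\geq R$. By \eqref{gH}, $|\varphi|\lesssim(\ell+r)^{-m}$. We claim
\begin{equation}\label{wall}
B\geq cP_1-CG,\qquad P_1:=g(x)H(y)\mathbf 1_{\{(x,y)\text{ far},\ r_x\leq5R\}}.
\end{equation}
For near pairs, $|B|\lesssim G$ by \eqref{path} and \eqref{gH}. For far pairs,
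\[
B=\sigma(x)\cdot v+O(G),\qquad v=\bar z-z(y),\quad|v|\lesssim H(y).
\]
If $r_x\geq R$ or $r_y\leq9\ell$, then $\sigma(x)\cdot v$ and $P_1$ are $O(G)$. Otherwise \eqref{cone} gives
\[
\Sigma\cdot v\geq H(y)|\cdot|^{-\beta},\qquad\Sigma_\ell\cdot v\geq H(y)(|\cdot|^{-\beta}-C\ell^{-\beta}).
\]
For $r_x\leq6\ell$ and large $C_0$, the second term of $\sigma'$ absorbs the resulting error $CSA\ell^{-\beta}H(y)$. For $r_x\geq6\ell$ only the second term is present. So $\sigma(x)\cdot v\gtrsim g(x)H(y)$, which proves \eqref{wall}.

\step2 Oscillations.

Let $\mathbf e(x')=(\exp(\mathrm i\rho^{-k\e}x_i))_{0\leq k\leq J,\,1\leq i\leq d}$. Its length is constant, $|\nabla^k\mathbf e|\lesssim\rho^{-k}$, and $[\mathbf e]\gtrsim\rho^\e\theta$. For the last bound, use the largest frequency not exceeding $2/|x'-y'|$.

Let $s_k=\ell(\rho/\ell)^{k\e}$ for $0\leq k\leq J$, and $s_{-1}=\ell$. Let $\zeta_k$ be a radial cut-off function equal to $1$ on $\{s_k/2\leq r\leq8s_{k-1}\}$, supported in $\{s_k/4\leq r\leq9s_{k-1}\}$, with $|\nabla^j\zeta_k|\lesssim r^{-j}$. Put $c_k=\rho^{-2-2\e}\mu(s_k)^{p-2}$. By \eqref{par1},
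\begin{equation}\label{ck}
\rho^{-2-2\e}\mu^{p-2}\lesssim c_k\lesssim\rho^{2\e}\mu^{q-2}\qquad\text{for }s_k/8\leq r\leq18s_{k-1}.
\end{equation}
With $a_k=\zeta_kg\mathbf e$ we define, for each $k$, the block
\[
u=x_na_k/c_k,\qquad\sigma=(0,a_k),\qquad\varphi=|a_k|^2/(2c_k).
\]
Its function $B$ is
\begin{equation}\label{Bk}
B_k=\frac{[a_k]^2}{2c_k}\gtrsim\frac{\rho^{2\e}}{c_k}\Gamma_k^2\theta^2,\qquad\Gamma_k:=(\zeta_kg)(x)+(\zeta_kg)(y).
\end{equation}
We have $|z|\lesssim S/(\rho c_k)\leq\Lambda$. For near pairs, separating the variation of $\zeta_k$ from that of $g\mathbf e$, we get
\[
[z]\lesssim(\rho c_k)^{-1}\Gamma_k\theta+\Lambda\big(|x'-y'|/r_x+|x_n-y_n|\big).
\]
By \eqref{ck}, this block satisfies $\mathcal E\lesssim B_k+G^+$ for near pairs.

Let $P_2=\sum_kB_k$. From \eqref{g}, \eqref{ck} and \eqref{Bk} we obtain
\begin{align}
P_2&\gtrsim\mu(y)^{2-q}(g(x)+g(y))^2\theta^2&&\text{for near pairs with }\rho\leq r_x\leq7\ell,\label{sup1}\\
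P_2&\gtrsim\rho^{6\e}\Lambda^p\theta^2&&\text{if }x'\in\textstyle\bigcup_iE_i.\label{sup2}
\end{align}
Comparing the components of $\mathbf e$ with frequencies $1$ and $\rho^{-1}$, we see that $|\partial_1^2(g\mathbf e)|\gtrsim\rho^{-2}g$. So the block $k=0$ satisfies $|D^2u|\gtrsim|x_n|\rho^{3\e-1}\Lambda$ on $E_1$. In case (I) we have $A\Lambda^p\rho^{-2}=\rho^{-\eta}$, and (d) follows.

\step3 Transport to the axis, in case (II) only.

We use one block for each $i\leq d$ and describe it for $i=1$. Let $0\leq\psi\in C_c^\infty(-2,2)$ with $\psi=1$ on $[-1,1]$. Let $\pi_\pm$ be smooth radial probability densities on $\R^{d-1}$. We take $\pi_+$ proportional to $\psi(|\hat x_1|/\rho)$, and $\pi_-$ a bump at scale $\varsigma$ supported in $\{\ell\leq|\hat x_1|\leq\ell+\varsigma\}$. Let $Y$ be the smooth radial field with $\dv Y=\pi_+-\pi_-$. Set
\[
M=\rho^{7\e}\Lambda^pA,\qquad\mathbf b=M\rho^{-1}\psi(x_1/\rho)Y(\hat x_1),\qquad\alpha=\dv_{\hat x_1}\mathbf b.
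\]
Then $\mathbf b$ is supported in $F_1$, and $|\nabla^k\mathbf b|\lesssim M\rho^{-1-k}(\rho+r)^{2-d}$. Moreover
\begin{equation}\label{alpha}
\alpha\geq cM\rho^{-d}\mathbf 1_{\{r\leq\rho\}}-C\rho^{7\e}\Lambda^p\mathbf 1_{E_1}.
\end{equation}
Let $\kappa=\Lambda\rho^2/\ell$. Let $0\leq\chi(x')\leq1$ be a cut-off function at scale $\ell$, equal to $1$ for $r\leq4\ell$ and to $0$ for $r\geq5\ell$. In the coordinates $(x_1,\hat x_1,x_n)$ define
\[
u=\kappa\chi\,e^{\mathrm ix_1/\rho},\qquad\sigma=\kappa^{-1}e^{\mathrm ix_1/\rho}\big(\mathrm i\rho\alpha,\ \mathbf b-\mathrm i\rho\,\partial_1\mathbf b,\ 0\big),\qquad\varphi=0.
\]
A direct computation gives $\dv\sigma=0$. Also $\sigma\cdot dz=0$, since $\chi=1$ on the support of $\sigma$. We have $|z|+\ell|\nabla z|\lesssim\Lambda$, so \eqref{slow} applies, and $|\sigma|+\rho|\nabla\sigma|\lesssim\rho^{7\e}\omega\lesssim g$. Finally,
\[
B=\alpha(x)\Big(1-\chi(y)\cos\frac{x_1-y_1}\rho\Big)+O\big(\kappa|\sigma(x)||\nabla\chi(y)|\big).
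\]
The error occurs only for $r_x\leq3\ell$ and $r_y\geq4\ell$. There it is at most
\[
CM(\rho\ell)^{-1}(\rho+r_x)^{2-d}\lesssim r_x^{-m}\varsigma/\ell\lesssim G.
\]
The bracket lies between $0$ and $C\theta^2$. We sum over $i$ and use \eqref{sup2} and \eqref{alpha}. For small $\ell$, these blocks together satisfy
\begin{equation}\label{transport}
B\geq cP_3-\tfrac12P_2-CG,\qquad P_3:=\rho^{7\e-\eta-m-2}|x'-y'|^2\mathbf 1_{\{r_x,r_y\in[\rho^2,\rho]\}}.
\end{equation}
In case (I) we put $P_3=0$.

\step4 Cutting off near the axis.

We modify the blocks of Steps 1 and 3 in $\{r\leq4\rho_0\}$. For Step 1, choose a smooth local potential of $\sigma'$ that vanishes at $0$. Multiply this potential, and the field $\mathbf b$ of Step 3, by a radial function rising from $0$ to $1$ on $[3\rho_0,4\rho_0]$. In both blocks, also multiply $u-u(0)$ by a radial function rising from $0$ to $1$ on $[\rho_0,2\rho_0]$.

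In this region we still have $\sigma\cdot dz=0$, so we obtain blocks with the same $\varphi$. Since $\mathbf b(0)=0$, they satisfy $|\sigma|+r|\nabla\sigma|\lesssim g$ and $|z|+r|\nabla z|\lesssim\Lambda$ there. The function $B$ changes only if $r_{\min}\leq4\rho_0$. In that case $|B|+P_1\lesssim G$, by \eqref{path} and $S\Lambda\leq\rho_0^{-m}$. So \eqref{wall} and \eqref{transport} remain valid.

\step5 Conclusion.

Let $P=cP_1+\frac12P_2+cP_3$. Then $B\geq P-CG$, and (c), (d) and the pointwise bounds in (a) hold. The integral in (a) is bounded by a multiple of
\[
\lambda\int_{\{r\leq5R\}}g+\Lambda^p\ell^d+\Lambda^pA+S\Lambda\rho_0^d\lesssim R^t+\rho\lesssim R.
\]

It remains to bound $\mathcal E$. For far pairs, $|z|\lesssim\mu$, $|\sigma|\lesssim g\mathbf 1_{\mathcal A}$ and \eqref{gH} give $\mathcal E\lesssim P_1+G$. For near pairs, only the stresses of Steps 1 and 3 are left. If $\rho\leq r_x\leq7\ell$, they satisfy $[\sigma]\lesssim(g(x)+g(y))\theta$, and we use \eqref{sup1}. Otherwise $[\sigma]\lesssim g(x)|x'-y'|/r_x$, and we use \eqref{gH}.
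\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:2}]
\step1 Superposition of the scales.

Let $\ell_{j+1}=\ell_j^{1+\e}$, with $\ell_1$ small, and index the objects of Lemma~\ref{L:scale} accordingly. All parameters are fixed powers of $\ell_j$. So there is an integer $J_1$ such that, whenever $k\geq j+J_1$, we have $\lambda_k\geq S_j^2$ and $r\geq10R_k$ on $\mathcal A_j$.

We add blocks whose indices agree modulo $J_1$ in the same components of the target. Their annuli are disjoint, so we obtain a block with finite-dimensional target. Its function $B$ is $\sum_jB_j$ minus at most $J_1$ cross terms $\sigma_j(x)\cdot z_k(y)$. These have $j\neq k$, $j\equiv k$ modulo $J_1$, $x\in\mathcal A_j$ and $y\in\mathcal A_k$.
\begin{itemize}
\item If $j<k$, the cross term is $O(S_j\mu(y))=O(\mu(y)^p)=O(G)$.
\item If $j>k$, it is $O(\Lambda_k|\sigma_j(x)|)$, which is at most $\frac12P_j$ by Lemma~\ref{L:scale}(c).
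\end{itemize}
At most $2J_1$ of the sets $\mathcal A_j$ contain $x$ or $y$. Let $P$ be the sum of the corresponding $P_j$. Any other index contributes $\varphi_j(y)-\varphi_j(x)$, which vanishes unless $\mathcal A_j$ separates $x$ from $y$. These contributions add up to $O(\sum_{\ell_j\geq r_{\min}}\ell_j^{-m})=O(G)$. Hence the superposed block satisfies
\begin{equation}\label{total}
B\geq\tfrac12P-CG,\qquad\mathcal E\lesssim P+G^+,\qquad|z|\lesssim\mu.
\end{equation}

\step2 The background.

We append two blocks. The first is $(\mu x',0,0)$. The trace of its gradient in $x'$ is $(d-\frac mp)\mu$, which provides the functional $\mathsf l$ of Lemma~\ref{L:ext}. For the second, take $(\Sigma,w)$ from Lemma~\ref{L:pairs}(a) with $a=\frac mp$ and $b=\frac m{p'}$, and set
\[
u=e^{\mathrm ix_n}w(x'),\qquad\sigma=(e^{\mathrm ix_n}\Sigma(x'),0),\qquad\varphi=\tfrac1pK(1)r^{-m}.
\]
Both blocks satisfy \eqref{slow}, and $|\sigma|+r|\nabla'\sigma|+|\partial_n\sigma|\lesssim\mu^{p-1}$. So $\mathcal E\lesssim G^+$ for both. The function $B$ of the second block is
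\[
B_0=K(1)\Big(\frac{r_y^{-m}}p+\frac{r_x^{-m}}{p'}\Big)-r_x^{-m/p'}r_y^{-m/p}K(c)\cos(x_n-y_n),\qquad c=\frac{x'\cdot y'}{r_xr_y}.
\]
In case (I) we have $m<d-2$. Young's inequality and $K(1)-K(c)\gtrsim1-c$ then give $B_0\gtrsim G^+$. In case (II) we still have, for some $\delta>0$ and $C_1$,
\[
B_0\geq\delta G^+-CG\,\mathbf 1_{\{C_1^{-1}\leq r_x/r_y\leq C_1\}}.
\]
We multiply $\sigma$ and $\varphi$ of this block by a large constant, which absorbs the error in \eqref{total}.

In case (II) the error for comparable radii remains. Let $C_1^{-1}\leq r_x/r_y\leq C_1$ and $\rho_j^{1+\e}=\rho_{j+1}\leq\max\{r_x,r_y\}\leq\rho_j$, with $j$ large. Then Lemma~\ref{L:scale}(d) gives $P\gtrsim\rho_j^{-\e}G$. So $P$ absorbs this error if we restrict $X$ to a sufficiently thin cylinder around the axis. In both cases the complete block satisfies
\[
B\gtrsim P+G^+\gtrsim\mathcal E,\qquad\langle z\rangle\approx\mu.
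\]

\step3 The integrand and minimality.

We have $[\sigma][z]\geq B(x,y)+B(y,x)\gtrsim|x-y|^2$, and $|z|\to\infty$ at the axis. So $z$ is a proper embedding. Lemma~\ref{L:ext} gives a smooth $f$ satisfying Assumption~\ref{ass}, with $\sigma=\partial f(Du)$ almost everywhere in a small ball centred at $0$.

The maps $u(\cdot,x_n)$ are bounded in $W^{1,p}$, so $u\in L^q$ by \eqref{M}. By Lemma~\ref{L:scale}(a), $\sigma\in L^{q'}$ and $\sigma\cdot Du\in L^1$. The two identities required in Lemma~\ref{L:min} hold for each $\sigma_j$, which is smooth and supported away from the axis, and they can be summed. They hold for the background because the boundary terms on $\{r=s\}$ tend to zero with $s$, as $m<d-1$. Thus $u$ is a local minimizer. Since $|Du|\lesssim r^{-m/p}$ and $m<n-2$, it is H\"older continuous if $p\geq n-2$.

\step4 Failure of \eqref{HD}.

In case (I), we have $|D(V(Du))|^2\gtrsim\mu^{p-2}|D^2u|^2$. By Lemma~\ref{L:scale}(d) this is not integrable near $0$. In case (II), \eqref{HD} and Sobolev's inequality would give $V(Du)\in L^{2d/m}_{\rm loc}$ on almost every slice $\{x_n={\rm const}\}$, because $m>d-2$. This contradicts $|V(Du)|\approx r^{-m/2}$.
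\end{proof}

\begin{remark}\label{R:1}
For general $N$, the bound $q\leq\frac{np}{n-2}$ for $W^{1,q}_{\rm loc}$-regularity is optimal. Use Lemma~\ref{L:pairs}(a) in dimension $n$, with $m<n-2$. The two background blocks on the punctured ball, without the factor $e^{\mathrm ix_n}$, satisfy \eqref{E} even with $q=p$. Lemmas~\ref{L:ext} and \ref{L:min} then give a minimizer with $|Du|\approx|x|^{-m/p}$. It is not in $W^{1,q}_{\rm loc}$ for $q\geq np/m$.
\end{remark}

\section{The scalar case - Proof of Theorem~\ref{T:3}}

\begin{proof}[Proof of Theorem~\ref{T:3}]
We use the following result of Cianchi and Sch\"affner \cite[Theorem 2.1 and Example 2.1]{CS}, which extends \cite{HS}. If $f$ is convex, $|z|^p\lesssim f(z)\lesssim1+|z|^q$ and \eqref{M} holds, then scalar local minimizers are locally bounded.

Let $f$ be normalized, and let $v=v_\e$ be the approximations from the proof of Theorem~\ref{T:1}. We write $f$ for $f_\e$. By the maximum principle the functions $v$ are uniformly bounded, and constants may now depend on this bound. By the theory for standard growth \cite[Chapter 8]{Giu}, $v\in W^{1,\infty}_{\rm loc}\cap W^{2,2}_{\rm loc}$.

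\step1 Square integrability of the stress.

The matrix $D\sigma=\partial^2f(Dv)D^2v$ has real eigenvalues, so $\operatorname{tr}((D\sigma)^2)\geq0$. This structure is also exploited in \cite{GM}. Since $\dv\sigma=0$, two integrations by parts give $\int D^2\phi\,\sigma\cdot\sigma\geq0$ for compactly supported $0\leq\phi\in W^{2,2}$.

Take $\phi=\zeta^k\psi(v)$, where $\zeta$ is a cut-off function, $k\geq2q$ and $\psi(v)=\|v\|_\infty^2-v^2$. We have $D^2v\,\sigma\cdot\sigma=\dv(f(Dv)\sigma)$ and $e-f(Dv)=f^*(\sigma)$. One more integration by parts yields
\[
2\int\zeta^kef^*(\sigma)\leq\int\psi\,D^2(\zeta^k)\sigma\cdot\sigma+\psi'\,(e+f^*(\sigma))\,\sigma\cdot\nabla\zeta^k\lesssim\int\zeta^{k-2}(1+e)|\sigma|.
\]
Since $|\sigma|^{q'}\lesssim1+f^*(\sigma)$, Young's inequality and \eqref{est:e} bound $\sigma$ in $L^{2q'}_{\rm loc}$, uniformly in $\e$. As $2q'>2\geq\underline r$, Steps 3 and 4 in the proof of Theorem~\ref{T:1} give \eqref{HD}.

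\step2 Higher integrability.

Let $w=\partial_sv$ and $\kappa\geq0$. We test $\dv\partial_s\sigma=0$ with $\zeta^2|w|^{p-2+\kappa}w$. In the term containing $\nabla\zeta$ we move $\partial_s$ off $\sigma$. Young's inequality and $|Dv|^{p-1}\lesssim|\sigma|$ give
\[
\int\zeta^2|w|^{2p-4+\kappa}\big(|\nabla w|^2+w^2\big)\lesssim\int_{\operatorname{supp}\zeta}|\sigma|^2|Dv|^\kappa.
\]
By Step 1 and the inequalities of H\"older and Sobolev, a local bound for $\int|Dv|^{q\kappa}$ gives one for $\int|Dv|^{q\kappa'}$, where
\[
q\kappa'=\frac n{n-2}(2p-2+\kappa).
\]
If $q<\frac n{n-2}(2p-1)$, then $\kappa'-\kappa$ has a positive lower bound on $[0,1]$. Starting from $\kappa=0$, finitely many iterations give $u\in W^{1,q}_{\rm loc}$. Finally, $\frac{p(n-1)}{n-1-p}<\frac n{n-2}(2p-1)$ for $2\leq p<\frac n2$.

\step3 Necessity of \eqref{M}.

We adapt Marcellini's example \cite{Mar91} to Assumption~\ref{ass}. Let $\alpha=\frac q{q-p}$. After decreasing $q$ we may assume $d-2<\alpha p<d\leq\alpha q$. For a suitable $c>0$, the function $u=c\,x_n^\alpha|x'|^{1-\alpha}$ solves the Euler--Lagrange equation of
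\[
f_0=\tfrac1p|z'|^p+\tfrac1q|z_n|^q
\]
near $(0,1)$, away from the axis. Along $Du$ the ratio $|z_n|^q/|z'|^p$ is constant.

Let $f_1$ have the same homogeneity as $f_0$ under $z\mapsto(s^{1/p}z',s^{1/q}z_n)$. We take it equal to $|z'|^{p-2p/q}z_n^2$ near $\{z_n=0\}$ and to $|z_n|^{q-2q/p}|z'|^2$ near $\{z'=0\}$, smooth away from $0$, and zero near the image of $Du$. For small $\delta$, the Hessian of $f_0+\delta f_1$ is positive definite on $\{f_0=1\}$. By scaling, it satisfies the bounds of Assumption~\ref{ass} away from $0$. A regularized maximum with a small multiple of $1+|z|^2$ removes the degeneracy at $0$.

Since $\alpha p<d$, the hypotheses of Lemma~\ref{L:min} hold, so $u$ is a local minimizer. As $|Du|\approx|x'|^{-\alpha}$, neither \eqref{HD} nor $u\in W^{1,q}_{\rm loc}$ holds.
\end{proof}

\begin{thebibliography}{99}
\bibitem{ALM} D.~Azagra, E.~Le Gruyer and C.~Mudarra, Explicit formulas for $C^{1,1}$ and $C^{1,\omega}_{\rm conv}$ extensions of $1$-jets in Hilbert and superreflexive spaces. \textit{J.\ Funct.\ Anal.} {\bf274} (2018).
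\bibitem{BS20} P.~Bella and M.~Sch\"affner, On the regularity of minimizers for scalar integral functionals with $(p,q)$-growth. \textit{Anal.\ PDE} {\bf13} (2020), 2241--2257.
\bibitem{BS21} P.~Bella and M.~Sch\"affner, Local boundedness and Harnack inequality for solutions of linear nonuniformly elliptic equations. \textit{Comm.\ Pure Appl.\ Math.} {\bf74} (2021), 453--477.
\bibitem{CKP14} M.~Carozza, J.~Kristensen and A.~Passarelli di Napoli, Regularity of minimizers of autonomous convex variational integrals. \textit{Ann.\ Sc.\ Norm.\ Super.\ Pisa Cl.\ Sci.\ (5)} {\bf13} (2014), 1065--1089.
\bibitem{CS} A.~Cianchi and M.~Sch\"affner, Local boundedness of minimizers under unbalanced Orlicz growth conditions. arXiv:2309.16803.
\bibitem{DKK} C.~De Filippis, L.~Koch and J.~Kristensen, Quantified Legendreness and the regularity of minima. arXiv:2312.14659.
\bibitem{ELM99} L.~Esposito, F.~Leonetti and G.~Mingione, Higher integrability for minimizers of integral functionals with $(p,q)$ growth. \textit{J.\ Differential Equations} {\bf157} (1999), 414--438.
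\bibitem{ELM04} L.~Esposito, F.~Leonetti and G.~Mingione, Sharp regularity for functionals with $(p,q)$ growth. \textit{J.\ Differential Equations} {\bf204} (2004), 5--55.
\bibitem{G87} M.~Giaquinta, Growth conditions and regularity, a counterexample. \textit{Manuscripta Math.} {\bf59} (1987), 245--248.
\bibitem{Giu} E.~Giusti, \textit{Direct Methods in the Calculus of Variations}. World Scientific, 2003.
\bibitem{GM} U.~Guarnotta and S.~Mosconi, A general notion of uniform ellipticity and the regularity of the stress field for elliptic equations in divergence form. \textit{Anal.\ PDE} {\bf16} (2023), 1955--1988.
\bibitem{HS} J.~Hirsch and M.~Sch\"affner, Growth conditions and regularity, an optimal local boundedness result. \textit{Commun.\ Contemp.\ Math.} {\bf23} (2021).
\bibitem{KK} B.~Kirchheim and J.~Kristensen, Differentiability of convex envelopes. \textit{C.\ R.\ Acad.\ Sci.\ Paris S\'er.\ I Math.} {\bf333} (2001), 725--728.
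\bibitem{Mar91} P.~Marcellini, Regularity and existence of solutions of elliptic equations with $p,q$-growth conditions. \textit{J.\ Differential Equations} {\bf90} (1991), 1--30.
\bibitem{MS16} C.~Mooney and O.~Savin, Some singular minimizers in low dimensions in the calculus of variations. \textit{Arch.\ Ration.\ Mech.\ Anal.} {\bf221} (2016), 1--22.
\bibitem{S21} M.~Sch\"affner, Higher integrability for variational integrals with non-standard growth. \textit{Calc.\ Var.\ Partial Differential Equations} {\bf60} (2021), Paper No.~77.
\bibitem{SY02} V.~\v Sver\'ak and X.~Yan, Non-Lipschitz minimizers of smooth uniformly convex functionals. \textit{Proc.\ Natl.\ Acad.\ Sci.\ USA} {\bf99} (2002), 15269--15276.
\end{thebibliography}
\end{document}
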